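\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\fg}{{\mathfrak{g}}}
\newcommand{\fn}{{\mathfrak{n}}}
\newcommand{\fa}{{\mathfrak{a}}}
\newcommand{\fu}{{\mathfrak{u}}}
\newcommand{\fk}{{\mathfrak{k}}}
\newcommand{\fb}{{\mathfrak{b}}}
\newcommand{\fsl}{{\mathfrak{sl}}}
\newcommand{\fso}{{\mathfrak{so}}}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bp}{\mathbb{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\title[Classical limits of spin chains]{On classical limits of spin chains\\ and the Feigin--Loktev conjecture}
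\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Ilin and Rybnikov, the classical limit in $U(\fg[t])$ of a Bethe subalgebra of the Yangian $Y(\fg)$ with semisimple twist is a universal Gaudin subalgebra, so it has no continuous parameters. We study the same limit for spaces of states. For the Gaudin chain this limit is the fusion product of Feigin and Loktev, who conjectured in 1999 that it is associative and independent of the evaluation points.

We disprove this conjecture for every simple Lie algebra of type $D$ or $E$. For each $n\ge4$ we give $n$ irreducible modules whose fusion product determines the $n$ points up to the obvious symmetries. We show that independence and associativity fail even for graded characters. It follows that the conjectured description of truncated Weyl modules as fusion products is false too. Finally, for every simple $\fg\neq\fsl_2$ we find a continuous family of irreducible $Y(\fg)$-modules with pairwise non-isomorphic classical limits.
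\end{abstract}

\maketitle

\section{Introduction}

\subsection{Classical limits of spin chains.}
Let $\fg$ be a complex simple Lie algebra. Its Yangian has a filtration $F_2$ with $\gr_2Y(\fg)=U(\fg[t])$. The integrals of the XXX chain with a semisimple twist $C$ come from the Bethe subalgebra $B(C)\subset Y(\fg)$. Ilin and Rybnikov \cite{ir} proved that $\gr_2B(C)$ is the universal Gaudin subalgebra of the centralizer of $C$. Thus the limit forgets the continuous parameter $C$ and keeps only its centralizer. For the trivial twist one gets the algebra $\mathcal A_\fg\subset U(\fg[t])^\fg$, which produces the integrals of the Gaudin chain.

Both chains have further continuous parameters, namely the positions $z_1,\dots,z_n$ of the sites. They enter through the space of states. When this space is generated by a highest vector, it inherits a filtration, and its associated graded is the $\fg[t]$-module on which the limit Hamiltonians act. We ask whether this module forgets the positions.

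\subsection{Fusion products.}
Let $\ul\lambda=(\lambda_1,\dots,\lambda_n)$ be dominant weights and let $\ul z=(z_1,\dots,z_n)$ be distinct complex numbers. The space of states of the Gaudin chain is the tensor product of irreducible evaluation modules
$$V=V_{\lambda_1}(z_1)\otimes\dots\otimes V_{\lambda_n}(z_n).$$
It is generated by the product $v$ of the highest vectors. Grade $U(\fg[t])$ by the total degree in $t$ and put $F^dV=U(\fg[t])_{\le d}\,v$. The graded $\fg[t]$-module
$$\cF(\ul\lambda,\ul z)=V_{\lambda_1}*\dots*V_{\lambda_n}=\bigoplus_{d\ge0}F^dV/F^{d-1}V$$
is the \emph{fusion product} of Feigin and Loktev \cite{fl}. It describes the collision of all sites: the annihilator of its cyclic vector is the limit, as $\varepsilon\to0$, of the annihilator of $v$ for the points $\varepsilon z_1,\dots,\varepsilon z_n$. The construction applies to graded cyclic $\fg[t]$-modules as well, so it can be iterated.

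\subsection{The Feigin--Loktev conjecture.}
It was conjectured in \cite{fl} that the fusion product is independent of $\ul z$ and associative. The multiplicities of irreducible $\fg$-modules in its graded components would then give canonical $q$-analogues of all tensor product multiplicities.

Independence is obvious for $n\le2$. It is known for $\fsl_2$ \cite{ff}, for fundamental modules in type $A$ \cite{cl}, and for several families of Demazure modules \cite{fol,cv,kl}. For Kirillov--Reshetikhin modules of any type, independence of the graded character follows from the work of Ardonne--Kedem and Di Francesco--Kedem \cite{ak,dk}, and Naoi \cite{naoi} obtained defining relations which do not involve $\ul z$. Flake, Fourier and Levandovskyy \cite{ffl} proposed to treat the general case through leading terms of the annihilator of $v$, and we take this point of view. We are not aware of an earlier counterexample with irreducible modules over a simple Lie algebra.

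\subsection{Dependence on the points.}
In Theorems A and B the algebra $\fg$ has type $D_r$ ($r\ge4$), $E_6$, $E_7$ or $E_8$. We label the trivalent vertex of the Dynkin diagram by $0$ and its neighbours by $1,2,3$, and we put
$$\mu_1=\omega_2+\omega_3,\qquad\mu_2=\omega_1+\omega_3,\qquad\mu_3=\omega_1+\omega_2.$$
An affine transformation of $\bc$, or a permutation of points carrying equal weights, never changes a fusion product. Our first result says that there may be no other isomorphisms at all.

\medskip

\noindent{\bf Theorem A.} \emph{Let $n\ge4$, let $s\ge n-3$ be an integer, and let
$$\ul\lambda=\big(s\mu_1,\ s\mu_2,\ s\mu_3,\ \underbrace{(2s-1)\omega_0,\ \dots,\ (2s-1)\omega_0}_{n-3}\big).$$
The $\fg[t]$-modules $\cF(\ul\lambda,\ul z)$ and $\cF(\ul\lambda,\ul z')$ are isomorphic if and only if $\ul z'$ is obtained from $\ul z$ by an affine transformation of $\bc$ and a permutation of $z_4,\dots,z_n$.}

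\medskip

So these fusion products form a family of the largest possible dimension $n-2$. The smallest case is $\fg=\fso_8$ with four factors of dimensions $56,56,56,28$. Here the points can be read off from the single relation \eqref{eq:small}. The same example refutes the conjecture that a truncated Weyl module is the fusion product attached to the most evenly split highest weight \cite{fo,kl,fmm}, see Corollary~\ref{cor:weyl}.

\subsection{Graded characters.}
One could still hope to keep the conjecture for graded characters, which is all that the $q$-analogues require. This is also impossible.

\medskip

\noindent{\bf Theorem B.}
{\itshape
\begin{enumerate}
\item Let $\ul\lambda=(\mu_1,\mu_1,\mu_2,\mu_2,\mu_3,\mu_3,\omega_0,\omega_0)$. The graded characters of $\cF(\ul\lambda,\ul z)$ for
$$\ul z=(2,-2,3,-3,4,-4,1,-1)\quad\text{and}\quad\ul z=(2,-2,3,-3,4,-4,1,0)$$
are different.
\item For every $q\ge1$ there are $5q$ dominant weights such that the graded character of their fusion product takes at least $\lfloor q/2\rfloor+1$ values as $\ul z$ varies.
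\item The modules
$$V_{\mu_1}*V_{\mu_2}*V_{\mu_3}*V_{\omega_0}*V_{\omega_0}\quad\text{and}\quad(V_{\mu_1}*V_{\mu_2}*V_{\mu_3})*V_{\omega_0}*V_{\omega_0}$$
have different graded characters, whichever points are used to form them.
\end{enumerate}}

\medskip

All three statements come from one formula, Proposition~\ref{pr:char}. It expresses a graded multiplicity through the linear relations among multiples of three polynomials in one variable.

\begin{rem}
The spaces $\Hom_\fg(V_\nu,\cF(\ul\lambda,\ul z))$ are graded modules over $\mathcal A_\fg$. By Theorem B, even their Poincar\'e polynomials depend on the direction in which the sites of the Gaudin chain collide.
\end{rem}

\subsection{The XXX chain.}
For an irreducible finite-dimensional $Y(\fg)$-module $W$ with highest vector $v$, let $\gr_2W$ be the associated graded of the filtration $F_2^{(d)}Y(\fg)\,v$. In this setting a branch point of the diagram is not needed.

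\medskip

\noindent{\bf Theorem C.} \emph{For every simple $\fg$ of rank at least $2$ there are irreducible finite-dimensional $Y(\fg)$-modules $W(z)$, $z\in\bc\setminus\br$, with a common highest $\fg$-weight, such that the $\fg[t]$-modules $\gr_2W(z)$ are pairwise non-isomorphic.}

\medskip

\begin{rem}
Our proofs of Theorems A and B need a trivalent vertex and at least four factors. We do not decide whether fusion products of irreducible modules are independent of the points in types $A$, $B$, $C$, $F$, $G$, or for three factors. There is no conflict with \cite{ak,dk,naoi}, since the $\mu_k$ are not multiples of fundamental weights.
\end{rem}

\subsection{}
Section 2 describes the relevant weight spaces as quotients of induced modules with an explicit filtered basis. Theorems A, B and C are proved in Sections 3, 4 and 5 respectively. Section 5 does not depend on the other sections.

\section{Fusion products and induced modules}

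\subsection{Notations and definitions.}
Let $\fg=\fn\oplus\fb$, where $\fb$ is the positive Borel subalgebra and $\fn$ is generated by the negative Chevalley generators $f_i$. We write $x[r]=x\otimes t^r$. We use the classical presentation \cite[\S21.4]{hum}
\begin{equation}\label{eq:pres}
V_\lambda=U(\fn)\Big/\sum_iU(\fn)f_i^{\langle\lambda,\alpha_i^\vee\rangle+1}.
\end{equation}

Let $X$ be a finite-dimensional graded $\fg[t]$-module generated by a $\fb[t]$-eigenvector of degree $0$. We denote by $X(z)$ the module on which $x\otimes g(t)$ acts as $x\otimes g(t+z)$ acts on $X$. For $X=V_\lambda$, placed in degree $0$, this is the evaluation module. By the Chinese remainder theorem, a tensor product $V$ of such modules at distinct points is generated by the product $v$ of their generators. The fusion product is $\gr V$. Since $v$ is a $\fb[t]$-eigenvector,
$$F^dV=U(\fn[t])_{\le d}\,v.$$
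Every cyclic $\fn[t]$-module is filtered by this formula, and its generator is always called $v$. The \emph{degree} of a nonzero vector is the least $d$ such that it lies in $F^d$. For a sum $\beta$ of simple roots we put $V[\beta]=U(\fn[t])_{-\beta}\,v$, and we say that the vectors of this space have \emph{depth} $\beta$. We write $\beta\le\beta'$ if $\beta'-\beta$ is a sum of simple roots.

\begin{lem}\label{le:sym}
\begin{enumerate}
\item The modules $\cF(\ul\lambda,\ul z)$ and $\cF(\ul\lambda,\ul z')$ are isomorphic if and only if their generators have the same annihilator in $U(\fg[t])$.
\item This holds if $\ul z'$ is obtained from $\ul z$ by an affine transformation, or by a permutation of points carrying equal weights.
\end{enumerate}
\end{lem}

\begin{proof}
The generator spans the weight space of weight $\sum\lambda_i$, which gives (1). The claim about permutations is clear. The substitution $t\mapsto ct+c'$ is a filtered automorphism of $U(\fg[t])$, and it turns the tensor product at $\ul z$ into the tensor product at $c\ul z+c'$. On the associated graded algebra it acts by the dilation $t\mapsto ct$. A dilation preserves every homogeneous left ideal.
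\end{proof}

\subsection{Reduction to $\fso_8$.}\label{ss:red}
The vertices $0,1,2,3$ define a subalgebra $\fg'\simeq\fso_8$ of $\fg$, with highest root
$$\theta=2\alpha_0+\alpha_1+\alpha_2+\alpha_3.$$
If $\beta$ involves only $\alpha_0,\dots,\alpha_3$, then $U(\fn[t])_{-\beta}\subset U(\fg'[t])$. Also, $U(\fg')v\subset V_\lambda$ is an irreducible $\fg'$-module. Hence the vectors of such depths in a fusion product for $\fg$, iterated or not, span the corresponding fusion product for $\fg'$. We will distinguish modules only by vectors of such depths. So \emph{until the end of Section 4 we assume that $\fg=\fso_8$}.

The letters $k,l,m$ always stand for $1,2,3$ in some order. The elements $f_1,f_2,f_3$ span an abelian subalgebra $\fa$. For $I\subset\{1,2,3\}$ put
$$b_I=\Big(\prod_{k\in I}\ad f_k\Big)f_0 .$$
We abbreviate $b_{\{k\}}$ and $b_{\{l,m\}}$ to $b_k$ and $b_{lm}$. We have $[f_k,b_I]=b_{I\cup\{k\}}$ for $k\notin I$, and $[f_k,b_I]=0$ for $k\in I$. Let $f_\theta$ be a root vector of weight $-\theta$. The eight elements $b_I$ and $f_\theta$ form a basis of an ideal $\fu$, and $\fn=\fa\oplus\fu$. The element $f_\theta$ is central in $\fn$. The bracket $[b_I,b_{I'}]$ is a multiple of $f_\theta$ if $I$ and $I'$ are complementary, and is zero otherwise.

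\subsection{Induced modules.}\label{ss:ind}
Fix a set $A\subset\bc$ with $p\ge0$ elements and a triple $\bQ=(Q_1,Q_2,Q_3)$ of monic polynomials of degree $q\ge1$ without zeros in $A$. Put
$$P=Q_1Q_2Q_3\prod_{a\in A}(t-a),\qquad n=\deg P=p+3q,$$
$$R_\emptyset=Q_1Q_2Q_3,\qquad R_{\{k\}}=Q_k,\qquad R_I=1\ \text{ for }|I|\ge2,\qquad P_I=P/R_I.$$
Let $\fk\subset\fn[t]$ be the $\bc[t]$-span of the elements
$$f_k\otimes Q_lQ_m,\qquad b_I\otimes P_I,\qquad f_\theta\otimes P.$$
This is a Lie subalgebra. Indeed, $P_{I\cup\{k\}}$ divides $Q_lQ_mP_I$, and for complementary $I,I'$ one of $P_I,P_{I'}$ equals $P$. Define
$$M=M(A,\bQ)=U(\fn[t])/U(\fn[t])\fk .$$
The following elements form a basis of a complement to $\fk$:
\begin{equation}\label{eq:modes}
f_k[r]\quad(r<2q),\qquad b_I[r]\quad(r<\deg P_I),\qquad f_\theta[r]\quad(r<n).
\end{equation}
Order them so that the $f_k[r]$ stand on the left, followed by the modes of $b_1,b_{23},b_2,b_{13},b_3,b_{12}$ in this order, and then by the rest. An ordered monomial in these elements, applied to $v$, will be called a \emph{basis monomial}.

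\begin{lem}\label{le:pbw}
\begin{enumerate}
\item The basis monomials of total $t$-degree at most $d$ form a basis of $F^dM$.
\item Let $x_1,\dots,x_j\in\fn[t]$. Then $x_1\cdots x_jv$ is a combination of basis monomials with at most $j$ factors. The coefficients of those with $j$ factors are found by multiplying the images of $x_1,\dots,x_j$ in the symmetric algebra of $\fn[t]/\fk$.
\item As an $\fn[t]$-module, $\gr M(\emptyset,\bQ)\simeq M(\emptyset,(t^q,t^q,t^q))$.
\end{enumerate}
\end{lem}

\begin{proof}
Add to \eqref{eq:modes} the generators of $\fk$ multiplied by powers of $t$, and place these on the right. We get a basis of $\fn[t]$ whose leading terms form a homogeneous basis. By the PBW theorem, the ordered monomials of degree at most $d$ in this basis form a basis of $U(\fn[t])_{\le d}$. The ordered monomials containing a factor from $\fk$ span $U(\fn[t])\fk$. This proves (1). Reordering a product changes it by products with fewer factors, which proves (2). The leading terms of elements of $\fk$ kill the generator of $\gr M$. So the second module in (3) maps to the first, and by (1) this map sends a basis to a basis.
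\end{proof}

The ideal $\fn\otimes P\bc[t]$ lies in $\fk$, so $M$ is a module over $\fn\otimes\bc[t]/(P)$. Each simple root $a$ of $P$ splits off a copy of $\fn$ from this Lie algebra. We denote by $u^{(a)}$ the action of $u\in U(\fn)$ through this copy. Explicitly,
$$x^{(a)}=x\otimes\frac{P(t)}{(t-a)P'(a)}\qquad(x\in\fn).$$
For $a\in A$ the polynomial $P_I$ is divisible by $t-a$, and so
\begin{equation}\label{eq:lagr}
b_I^{(a)}\equiv\frac{R_I(a)}{P'(a)}\ b_I\otimes\frac{P_I(t)}{t-a}\pmod{\fk}.
\end{equation}

Now fix $s\ge1$. Let $N\subset M$ be the submodule generated by the vectors $(f_0^{2s})^{(a)}v$, $a\in A$, and put $L=L(A,\bQ)=M/N$.

\begin{lem}\label{le:model}
In each of the following cases there is a surjection of $\fn[t]$-modules $L\to V$, $v\mapsto v$, which is an isomorphism of filtered spaces in every depth $\beta\le s\theta$.
\begin{enumerate}
\item All roots of $P$ are simple, and
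$$V=\bigotimes_{k=1}^3\ \bigotimes_{Q_k(z)=0}V_{s\mu_k}(z)\ \otimes\ \bigotimes_{a\in A}V_{(2s-1)\omega_0}(a).$$
\item $s=1$, $Q_1=Q_2=Q_3=t-z$, and $V=X(z)\otimes\bigotimes_{a\in A}V_{\omega_0}(a)$, where $X=V_{\mu_1}*V_{\mu_2}*V_{\mu_3}$ is formed with any three distinct points.
\end{enumerate}
\end{lem}

\begin{proof}
Both filtrations are generated by $v$. So it is enough to find a surjection which is bijective in these depths. Since $\fk$ is a $\bc[t]$-submodule, it is compatible with the decomposition of $\fn\otimes\bc[t]/(P)$ given by the Chinese remainder theorem. Its component at $a\in A$ is $\fa$. By \eqref{eq:pres} we obtain
\begin{equation}\label{eq:split}
L(A,\bQ)=M(\emptyset,\bQ)\otimes\bigotimes_{a\in A}V_{(2s-1)\omega_0}(a).
\end{equation}

(1) The component of $\fk$ at a root of $Q_k$ is spanned by $f_k$, $f_0$ and $[f_k,f_0]$. Therefore $M(\emptyset,\bQ)$ is the tensor product, over all $k$ and all roots of $Q_k$, of the evaluation modules $U(\fn)/(U(\fn)f_0+U(\fn)f_k)$. By \eqref{eq:pres}, $V_{s\mu_k}$ is the quotient of such a module by the relations $f_l^{s+1}v=f_m^{s+1}v=0$. They have no effect in depths $\beta\le s\theta$, because the coefficients of $\alpha_l$ and $\alpha_m$ in $\beta$ are at most $s$.

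(2) Apply (1) with $A=\emptyset$ and $s=q=1$, and pass to associated graded modules. By Lemma~\ref{le:pbw}(3) we get a surjection $M(\emptyset,(t,t,t))\to X$ which is bijective in depths $\beta\le\theta$. Shift it by $z$ and use \eqref{eq:split}.
\end{proof}

\subsection{Separating the subalgebra $\fa$.}
Let $S$ be the polynomial algebra in the elements $f_k[r]$, $r<2q$, and let $M'=U(\fu[t])v$. The space $M'$ is spanned by the basis monomials without factors $f_k[r]$. We give it the filtration induced from $M$. By Lemma~\ref{le:pbw}, multiplication is an isomorphism of filtered spaces $S\otimes M'\to M$. Let $N'\subset M'$ be the span of the vectors
\begin{equation}\label{eq:Nprime}
\big((\ad f_1)^{j_1}(\ad f_2)^{j_2}(\ad f_3)^{j_3}f_0^{2s}\big)^{(a)}v,\qquad a\in A,\quad j_1,j_2,j_3\ge0.
\end{equation}

\begin{prop}\label{pr:sep}
In every depth $\beta\le s\theta$ we have $N=S\otimes N'$. Consequently, in these depths
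$$\gr L=S\otimes(\gr M'/\gr N').$$
\end{prop}

\begin{proof}
The generators of $N$ have depth $2s\alpha_0$, and the coefficient of $\alpha_0$ in $\beta$ is at most $2s$. Hence $N[\beta]$ is obtained from the generators by the action of $U(\fa[t])=S\cdot U(\fa[t]\cap\fk)$. An element $f_k\otimes g$ of $\fk$ kills $v$, so for $u\in U(\fn)$ we have
$$(f_k\otimes g)\,u^{(a)}v=g(a)\,[f_k,u]^{(a)}v.$$
For $g=Q_lQ_m$ the number $g(a)$ is nonzero. Thus the $U(\fa[t]\cap\fk)$-span of the generators is exactly $N'$.
\end{proof}

\section{Recovering the points from a fusion product}

Let $\ul\lambda$ and $\ul z$ be as in Theorem A. We take
$$q=1,\qquad Q_k=t-z_k,\qquad A=\{z_4,\dots,z_n\},$$
so that $1\le p=n-3\le s$. For a triple $e=(e_1,e_2,e_3)$ of non-negative integers with sum $|e|=s$, put
$$B_e=\prod_{k=1}^3b_k[n-2]^{e_k}\,b_{lm}[n-1]^{e_k}\in U(\fn[t]).$$

\begin{lem}\label{le:top}
Every basis monomial in $M'[s\theta]$ has degree at most $s(2n-3)$. Equality holds exactly for the monomials $B_ev$.
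\end{lem}

\begin{proof}
Let $\phi$ be the linear function on the root lattice with $\phi(\alpha_0)=n-3$ and $\phi(\alpha_k)=1$. We compare the largest mode allowed in \eqref{eq:modes} with the value of $\phi$ on the corresponding positive root:
$$\begin{array}{c|ccccc}
&b_\emptyset&b_k&b_{lm}&b_{\{1,2,3\}}&f_\theta\\\hline
\text{largest mode}&n-4&n-2&n-1&n-1&n-1\\
\phi&n-3&n-2&n-1&n&2n-3
\end{array}$$
So the degree is at most $\phi(s\theta)=s(2n-3)$, with equality exactly when all factors have the form $b_k[n-2]$ or $b_{lm}[n-1]$. Suppose that these occur $e_k'$ and $e_k$ times respectively. The depth is $s\theta$ if and only if $\sum_k(e_k+e_k')=2s$ and $e_k'+e_l+e_m=s$ for all $k$. These equations are equivalent to $|e|=s$ and $e'=e$.
\end{proof}

For $\xi=(\xi_1,\xi_2,\xi_3)\in\bc^3$ define an element of $U(\fn[t])$, which does not involve $\ul z$, by
$$B(\xi)=\sum_{|e|=s}\frac{\xi_1^{e_1}\xi_2^{e_2}\xi_3^{e_3}}{(e_1!\,e_2!\,e_3!)^2}\,B_e .$$
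For $a\in A$ put $\xi(a)=(a-z_1,a-z_2,a-z_3)$. Different $a$ give different points of $\bp^2$.

\begin{prop}\label{pr:torelli}
Let $\xi\ne0$. Then $B(\xi)$ annihilates the generator of $\cF(\ul\lambda,\ul z)$ if and only if $\xi$ is proportional to $\xi(a)$ for some $a\in A$.
\end{prop}

\begin{proof}
By \eqref{eq:Nprime}, the space $N'[s\theta]$ is spanned by the $p$ vectors $u^{(a)}v$, where
$$u=\frac1{(s!)^3}(\ad f_1)^s(\ad f_2)^s(\ad f_3)^sf_0^{2s}=\sum b_{I_1}\cdots b_{I_{2s}}.$$
The sum runs over all sequences of subsets in which each of $1,2,3$ belongs to exactly $s$ of the subsets.

We compute the coefficient of $B_ev$ in $u^{(a)}v$ by Lemma~\ref{le:pbw}(2). There are $(2s)!/(e_1!e_2!e_3!)^2$ sequences which contribute. By \eqref{eq:lagr}, the largest mode of $b_I$ occurs in $b_I^{(a)}$ with the coefficient $R_I(a)/P'(a)$. Here $R_{\{k\}}(a)=a-z_k$ and $R_{\{l,m\}}(a)=1$. Together with Lemma~\ref{le:top} this gives
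\begin{equation}\label{eq:lead}
u^{(a)}v=\frac{(2s)!}{P'(a)^{2s}}\,B(\xi(a))\,v+\text{terms of degree less than }s(2n-3).
\end{equation}

Given at most $s+1$ distinct points of $\bp^2$, there is a product of $s$ linear forms which is nonzero at a chosen one and vanishes at the others. Since the $B_ev$ are linearly independent in $\gr M'$, it follows that the vectors $B(\xi)v$ attached to at most $s+1$ distinct points are linearly independent in $\gr M'$.

We use this twice. First, the $p$ leading terms in \eqref{eq:lead} are independent, so they form a basis of $\gr N'[s\theta]$. Second, since $p+1\le s+1$, the vector $B(\xi)v$ lies in their span only if $\xi$ is proportional to some $\xi(a)$. Finally, $\gr M'[s\theta]/\gr N'[s\theta]$ embeds into $\cF(\ul\lambda,\ul z)$ by Proposition~\ref{pr:sep} and Lemma~\ref{le:model}(1).
\end{proof}

\subsection{Proof of Theorem A}
One direction is Lemma~\ref{le:sym}(2). Conversely, let $\cF(\ul\lambda,\ul z)\simeq\cF(\ul\lambda,\ul z')$. By Lemma~\ref{le:sym}(1) and Proposition~\ref{pr:torelli}, there is a bijection $a\mapsto a'$ from $\{z_4,\dots,z_n\}$ to $\{z_4',\dots,z_n'\}$ such that
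$$(a'-z_1':a'-z_2':a'-z_3')=(a-z_1:a-z_2:a-z_3).$$
This equality says that some affine transformation takes $(z_1,z_2,z_3,a)$ to $(z_1',z_2',z_3',a')$. It is determined by the images of $z_1$ and $z_2$, so it is the same for all $a$. \qed

\begin{rem}
For $n=4$ and $s=1$ the proof shows that the three vectors $b_k[2]\,b_{lm}[3]\,v$ in $V_{\mu_1}*V_{\mu_2}*V_{\mu_3}*V_{\omega_0}$ satisfy exactly one linear relation, namely
\begin{equation}\label{eq:small}
\Big((z_4-z_1)\,b_1[2]b_{23}[3]+(z_4-z_2)\,b_2[2]b_{13}[3]+(z_4-z_3)\,b_3[2]b_{12}[3]\Big)v=0 .
\end{equation}
\end{rem}

\subsection{Truncated Weyl modules.}
For a dominant weight $\Lambda$, the truncated Weyl module $W_n(\Lambda)$ is the largest finite-dimensional graded module over $\fg\otimes\bc[t]/(t^n)$ generated by a $\fb[t]$-eigenvector of weight $\Lambda$. The ideal $\fg\otimes\prod_i(t-z_i)\bc[t]$ kills a tensor product of evaluation modules, so $t^n\fg[t]$ kills its associated graded. Hence $W_n(\Lambda)$ maps onto $\cF(\ul\lambda,\ul z)$ whenever $\lambda_1+\dots+\lambda_n=\Lambda$.

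Chari, Fourier and Sagaki \cite{cfs} compare such $n$-tuples as follows. One has $\ul\lambda\preceq\ul\lambda'$ if, for every positive root $\alpha$ and every $j$, the sum of the $j$ smallest numbers $\langle\lambda_i,\alpha^\vee\rangle$ is at most the same sum for $\ul\lambda'$. It was conjectured that $W_n(\Lambda)\simeq\cF(\ul\lambda,\ul z)$ when $\ul\lambda$ is maximal, see \cite{fo,kl,fmm}.

\begin{cor}\label{cor:weyl}
Let $\fg=\fso_8$ and $\Lambda=\omega_0+2(\omega_1+\omega_2+\omega_3)$. The tuple $\ul\lambda=(\mu_1,\mu_2,\mu_3,\omega_0)$ is maximal, but $\dim W_4(\Lambda)>\dim\cF(\ul\lambda,\ul z)$.
\end{cor}

\begin{proof}
Up to order, the values of the four weights on a positive coroot are $(0,0,0,1)$, $(0,0,1,1)$, $(0,1,1,1)$, $(1,1,1,2)$, $(1,2,2,2)$ or $(2,2,2,2)$. They always differ by at most $1$, so the tuple is maximal. If the dimensions were equal, all the modules $\cF(\ul\lambda,\ul z)$ would be isomorphic to $W_4(\Lambda)$. This contradicts Theorem A.
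\end{proof}

\section{Graded characters}

In this section $s=1$, while $A$ and $\bQ$ are arbitrary as in \ref{ss:ind}, with $p\ge1$. Put
$$D=2n-2-q=2p+5q-2.$$
For an integer $j$, let $\rho_j=\rho_j(A,\bQ)$ be the dimension of the space of functions on $A$ spanned by
$$t^iQ_1,\quad t^iQ_2,\quad t^iQ_3\qquad(0\le i<j).$$
For $J\subset\{1,2,3\}$, let $N_J'$ be the part of $N'$ of depth $2\alpha_0+\sum_{k\in J}\alpha_k$. It consists of the vectors
$$r_J(c)=\sum_{a\in A}c_aP'(a)^2\sum_{I\subset J}(b_Ib_{J\setminus I})^{(a)}v,\qquad c\in\bc^A.$$
To each $c$ we attach the functional $\ell_c(g)=\sum_ac_ag(a)$ on $\bc[t]$.

\begin{lem}\label{le:degree}
The map $c\mapsto r_J(c)$ is injective. The vector $r_J(c)$ lies in $F^dM$ if and only if, for every $I\subset J$, the functional $\ell_c$ vanishes on all multiples of $R_IR_{J\setminus I}$ of degree less than $2n-2-d$.
\end{lem}

\begin{proof}
Let $c\ne0$, $I\subset J$ and $I'=J\setminus I$. By Lemma~\ref{le:pbw}(2) and \eqref{eq:lagr}, the basis monomial with the factors $b_I[i]$ and $b_{I'}[i']$ occurs in $r_J(c)$ with a coefficient equal to $1$ or $2$ times the coefficient of $x^iy^{i'}$ in the polynomial
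$$P_I(x)P_{I'}(y)\sum_{a\in A}\frac{c_aR_I(a)R_{I'}(a)}{(x-a)(y-a)}
=P_I(x)P_{I'}(y)\sum_{j,j'\ge0}\frac{\ell_c(t^{j+j'}R_IR_{I'})}{x^{j+1}y^{j'+1}} .$$
Let $j_0$ be the least integer $j\ge0$ with $\ell_c(t^jR_IR_{I'})\ne0$. Since $R_IR_{I'}$ has no zeros in $A$, this integer exists and $j_0\le p-1$. The right-hand side shows that the polynomial is nonzero and has total degree
\begin{equation}\label{eq:deg}
2n-2-\deg(R_IR_{I'})-j_0 .
\end{equation}
This number is at most $d$ exactly when the condition of the lemma holds for $I$.

The only other basis monomials which can occur in $r_J(c)$ are the $f_\theta[r]v$ with $r\le n-1$, for $J=\{1,2,3\}$. In that case the number \eqref{eq:deg} for $I=\{1\}$ is at least $2n-2-q-(p-1)=n-1+2q$. So these monomials do not affect the degree of $r_J(c)$.
\end{proof}

\begin{prop}\label{pr:char}
Fix $p$, $q$ and $d$. The numbers
$$\dim F^dL[\beta]\quad(\beta<\theta)\qquad\text{and}\qquad\dim F^dL[\theta]-\rho_{D-d}(A,\bQ)$$
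do not depend on $A$ and $\bQ$. If $V$ is one of the modules of Lemma~\ref{le:model} and $\Lambda$ is its highest weight, then
\begin{equation}\label{eq:mult}
\dim\Hom_\fg(V_{\Lambda-\theta},F^dV)=\gamma(p,q,d)+\rho_{D-d}(A,\bQ),
\end{equation}
where the integer $\gamma(p,q,d)$ depends only on $p,q,d$.
\end{prop}

\begin{proof}
The products $R_IR_{J\setminus I}$ are as follows:
$$\begin{array}{c|c|c|c}
J=\emptyset&J=\{k\}&J=\{k,l\}&J=\{1,2,3\}\\\hline
(Q_1Q_2Q_3)^2&Q_k\cdot Q_1Q_2Q_3&Q_kQ_l,\ \ Q_1Q_2Q_3&Q_1,\ Q_2,\ Q_3,\ \ Q_1Q_2Q_3
\end{array}$$
In each of the first three cases the first polynomial $G$ listed divides all the others. It has no zeros in $A$. So Lemma~\ref{le:degree} imposes exactly $\min(p,\max(0,2n-2-d-\deg G))$ independent conditions on $c$, and $\dim(N_J'\cap F^dM)$ depends only on $J,p,q,d$. In the last case the lemma gives
$$\dim(N'_{\{1,2,3\}}\cap F^dM)=p-\rho_{D-d}.$$

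We have $\dim F^dL[\beta]=\dim F^dM[\beta]-\dim(N[\beta]\cap F^dM)$. The first term is independent of $A$ and $\bQ$ by Lemma~\ref{le:pbw}. By Proposition~\ref{pr:sep}, the second term is the sum of the numbers $\dim(N_J'\cap F^{d-\deg\sigma}M)$ over all pairs of a subset $J$ and a monomial $\sigma\in S$ such that $\sigma N'_J$ has depth $\beta$. The subset $J=\{1,2,3\}$ appears only for $\beta=\theta$, and then with $\sigma=1$. This proves the first assertion.

The space $F^dV$ is a $\fg$-module with weights at most $\Lambda$. Characters of irreducible modules are unitriangular. So the multiplicity of $V_{\Lambda-\theta}$ equals $\dim F^dV[\theta]$ plus a linear combination of the numbers $\dim F^dV[\beta]$, $\beta<\theta$, with coefficients depending only on $\Lambda$. Now \eqref{eq:mult} follows from Lemma~\ref{le:model}.
\end{proof}

\subsection{Proof of Theorem B}
By \eqref{eq:mult}, it is enough in each case to compare the numbers $\rho_j$.

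(1) Here $p=q=2$, $D=12$ and $\bQ=(t^2-4,\ t^2-9,\ t^2-16)$. On $A=\{1,-1\}$ all three polynomials are constant, so $\rho_1=1$. For $A=\{1,0\}$ the vectors of values are $-(3,8,15)$ and $-(4,9,16)$, so $\rho_1=2$. In both cases $\rho_j=2$ for $j\ge2$. Thus one copy of $V_{\Lambda-\theta}$ moves from degree $12$ to degree $11$ when the last point moves from $-1$ to $0$.

(2) Take each $\mu_k$ with multiplicity $q$, and $\omega_0$ with multiplicity $p=2q$. For an integer $0\le i\le q/2$ put
$$Q_1=t^q-1,\qquad Q_2=t^q-2,\qquad Q_3=t^q+\varepsilon t^i-3,$$
where $\varepsilon\ne0$ is so small that $Q_1Q_2Q_3$ has simple roots. Let $A$ be any set of $2q$ other points. The span of the $Q_k$ is the span of $1,t^i,t^q$. So $\rho_j$ is the rank on $A$ of the monomials with exponents in
$$[0,j)\cup[i,i+j)\cup[q,q+j).$$
For $j\le i$ these intervals are disjoint and lie in $[0,p)$, so $\rho_j=3j$. For $j>i$ the first two intervals overlap, so $\rho_j<3j$. Hence different $i$ give different graded characters.

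(3) Here $p=2$ and $q=1$. For the first module we use Lemma~\ref{le:model}(1). The three polynomials $Q_k$ are distinct and span all polynomials of degree at most $1$, so $\rho_1=2$. For the second module we use Lemma~\ref{le:model}(2). The three polynomials coincide, so $\rho_1=1$. \qed

\section{Classical limits of Yangian modules}

\subsection{The modules $W(z)$.}
Now $\fg$ is any simple Lie algebra of rank at least $2$, with an invariant form which is positive on real combinations of roots. We use Drinfeld's generators $x^\pm_{i,r},h_{i,r}$ of $Y(\fg)$ \cite{dr}. They have degree $r$ for the filtration $F_2$, and the leading term of $x^-_{i,r}$ in $U(\fg[t])$ is $f_i[r]$ for a suitable normalization of $f_i$ \cite{lev,wend}. We need the triangular decomposition of $Y(\fg)$ and the relations
$$[x^+_{i,r},x^-_{j,r'}]=\delta_{ij}h_{i,r+r'},\qquad[h_{i,0},x^-_{j,r}]=-(\alpha_i,\alpha_j)x^-_{j,r},$$
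$$[h_{i,r+1},x^-_{j,r'}]-[h_{i,r},x^-_{j,r'+1}]=-\tfrac12(\alpha_i,\alpha_j)\big(h_{i,r}x^-_{j,r'}+x^-_{j,r'}h_{i,r}\big).$$
Put $h_i(u)=1+\sum_{r\ge0}h_{i,r}u^{-r-1}$ and $d_i=(\alpha_i,\alpha_i)/2$. By \cite{dr}, for any monic polynomials $\pi_i$ there is an irreducible finite-dimensional module with a highest vector $v$ such that
$$x^+_{i,r}v=0,\qquad h_i(u)v=H_i(u)v,\qquad H_i(u)=\pi_i(u+d_i)/\pi_i(u).$$

Fix adjacent vertices $i,j$ and put $\kappa=-(\alpha_i,\alpha_j)/2>0$. For $z\in\bc\setminus\br$ let
$$u_1=\kappa+d_i,\qquad w_1=0,\qquad u_2=z,\qquad w_2=z+\kappa+d_j.$$
Let $W(z)$ be the irreducible module for which $\pi_i$ has the roots $u_1,u_2$, the polynomial $\pi_j$ has the roots $w_1,w_2$, and all other polynomials equal $1$. The pairs $(u_1,w_1)$ and $(u_2,w_2)$ describe two sites of an XXX chain, and $z$ is their relative position.

Define linear maps $\Phi,\Psi:\bc[u,w]\to W(z)$ by
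$$\Phi(u^rw^{r'})=x^-_{i,r}x^-_{j,r'}v,\qquad\Psi(u^rw^{r'})=x^-_{j,r'}x^-_{i,r}v .$$
The next proof uses a small case of the residue pairing known from the theory of shuffle algebras, cf.\ \cite{enr}.

\begin{lem}\label{le:six}
The vector $\eta=\Phi(\varphi)+\Psi(\psi)$ is zero if and only if the polynomial
$$G=(u-w+\kappa)\varphi+(u-w-\kappa)\psi$$
vanishes at the six distinct points
$$(u_1,w_1),\quad(u_1,u_1+\kappa),\quad(u_1,w_2),\quad(u_2,w_2),\quad(w_2+\kappa,w_2),\quad(u_2,w_1).$$
\end{lem}

\begin{proof}
Since $W(z)$ is irreducible, $\eta=0$ if and only if $\eta$ is killed by all the products $x^+_{j,r'}x^+_{i,r}$ and $x^+_{i,r}x^+_{j,r'}$. Extend the notation $x_j^-(w^r)=x^-_{j,r}$ linearly. The defining relations give
$$h_i(u)\,x_j^-(g)=x_j^-\Big(\frac{u-w+\kappa}{u-w-\kappa}\,g\Big)h_i(u),\qquad g\in\bc[w],$$
where the fraction is expanded in $u^{-1}$. The same holds with $i$ and $j$ exchanged. Let $\Res_u$ denote the coefficient of $u^{-1}$ at infinity, that is, the sum of all finite residues. Moving the raising operators to the right, we obtain
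\begin{align*}
x^+_{j,r'}x^+_{i,r}\,\eta&=\Res_w\Res_u\frac{u^rw^{r'}H_i(u)H_j(w)\,G}{u-w-\kappa}\ v,\\
x^+_{i,r}x^+_{j,r'}\,\eta&=\Res_u\Res_w\frac{u^rw^{r'}H_i(u)H_j(w)\,G}{u-w+\kappa}\ v .
\end{align*}

In the first formula the inner residue is $H_j(w)$ times a polynomial in $w$. So the outer residue is taken at $w=w_1$ and $w=w_2$. For these $w$ the inner one is taken at $u=u_1$, $u=u_2$ and $u=w+\kappa$. The point $(w_1+\kappa,w_1)$ does not contribute, because $H_i(w_1+\kappa)=0$. Since $z\notin\br$ and $\kappa,d_i,d_j>0$, all the other poles are simple and have nonzero residues. So the first expression is a linear combination, with nonzero coefficients, of the values of $u^rw^{r'}G$ at the four points $(u_a,w_b)$ and at $(w_2+\kappa,w_2)$. It vanishes for all $r,r'$ if and only if $G$ vanishes at these five points.

In the same way, since $H_j(u_2+\kappa)=0$, the second formula gives the four points $(u_a,w_b)$ and the point $(u_1,u_1+\kappa)$.
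\end{proof}

\begin{prop}\label{pr:yang}
Let $c,c'\in\bc$. The equality
$$\big(c\,f_i[1]f_j[1]+c'f_j[1]f_i[1]\big)v=0$$
holds in $\gr_2W(z)$ if and only if $c(z+\kappa)+c'(z-\kappa)=0$.
\end{prop}

\begin{proof}
Put $g=(u-u_1)(w-w_2)$. The equality holds if and only if the vector $\eta=c\,\Phi(g)+c'\Psi(g)$ lies in $F_2^{(1)}Y(\fg)v$. Since $\gr_2W(z)=U(\fn[t])v$, this means that $\eta=\Phi(\varphi)+\Psi(\psi)$ for some $\varphi,\psi$ of degree at most $1$.

Suppose that such $\varphi,\psi$ exist. Their polynomial $G$ has degree at most $2$, and its quadratic part is divisible by $u-w$. By Lemma~\ref{le:six} it agrees at the six points with
$$G_\eta=g\cdot\big(c(u-w+\kappa)+c'(u-w-\kappa)\big).$$
So $G$ has three zeros on the line $u=u_1$ and three zeros on the line $w=w_2$. Hence it is a constant multiple of $g$. The quadratic part $uw$ of $g$ is not divisible by $u-w$. Therefore $G=0$ and $\eta=0$.

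Thus the equality holds if and only if $\eta=0$. The polynomial $g$ vanishes at the first five points of Lemma~\ref{le:six}, and does not vanish at $(u_2,w_1)=(z,0)$. So $\eta=0$ if and only if the second factor of $G_\eta$ vanishes at $(z,0)$.
\end{proof}

\subsection{Proof of Theorem C}
All the modules $W(z)$ have highest weight $2\omega_i+2\omega_j$, and the highest weight space is one-dimensional. So an isomorphism $\gr_2W(z)\simeq\gr_2W(z')$ forces the generators to have the same annihilator. By Proposition~\ref{pr:yang},
$$\frac{z+\kappa}{z-\kappa}=\frac{z'+\kappa}{z'-\kappa}.$$
Since $\kappa\ne0$, this gives $z=z'$. \qed

\end{document}
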